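\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\remark}{\noindent{\bf Remark:\ }}
\newcommand{\remarks}{\noindent{\bf Remarks:\ }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE\bf The Structure of Brownian Motions and\\[1mm]
Gaussian Measures on Abelian Polish Groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.5cm}
\noindent
{\bf Abstract}--
{\footnotesize We prove that every Brownian motion on an abelian Polish
group is the image of a Brownian motion with drift on a reflexive Banach
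space under a continuous homomorphism. As applications we obtain the
Kac--Bernstein theorem on the abelian Polish groups with unique division
by two, and we show that every Gaussian measure on a separable
$F$-space, locally convex or not, is carried by a compactly embedded
Banach space.}

\section{Introduction}

Brownian motion can be defined on any abelian topological group $G$, as
a continuous process with stationary independent increments. Following
Bernstein, one can also call a law on $G$ Gaussian if the sum and the
difference of two independent samples are independent. There is an
obvious way to produce such objects: take a Brownian motion, or a
Gaussian measure, on a Banach space and send it into $G$ by a continuous
homomorphism. The question is whether there are any others.

The answer is classical for separable Fr\'echet spaces (cf.\ \cite{BOG},
Chapter 3) and for locally compact abelian groups (cf.\ \cite{FEL,PAR}).
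The proofs use the continuous seminorms in the first case and the
characters in the second. A general abelian Polish group has neither. The
difficulty is already present for $F$-spaces, i.e., complete metric
linear spaces. Such a space may have a trivial dual, and the convex hull
of a compact subset may be unbounded. Byczkowski and Inglot \cite{B-I}
studied the series expansions of Gaussian measures on these spaces.
Tsirelson \cite{TS98} proved that a Brownian motion on an abelian Polish
group generates the same noise as a family of real Brownian motions, and
deduced that a Brownian motion on a separable $F$-space is a Gaussian
process. These results give measurable representations. As far as we
know, the existence of a continuous one has remained open, as has the
existence of convex compact sets of positive Gaussian measure in an
$F$-space.

In this paper we settle both questions. Every Brownian motion on an
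abelian Polish group comes from a reflexive Banach space
(Theorem \ref{main}). If division by two is uniquely defined, the same
holds for the Gaussian measures, up to a translation and a compact
subgroup (Theorem \ref{KB}). In particular every Gaussian measure on a
separable $F$-space has a Banach support (Corollary \ref{F-cor}).

The main step is a modification theorem (Theorem \ref{version}): a
group-valued Wiener functional which is almost surely affine in each
Cameron--Martin direction agrees almost surely with a continuous affine
map on a Banach space of full measure. Since $G$ offers no convex sets,
the norm has to be built from the Gaussian measure. For this we rely on
the recent solution of Talagrand's convexity problem \cite{TAL} by Hua,
Song and Tudose \cite{HST}, which followed the work of Song \cite{SON};
see \cite{MAZ} for the form used here and \cite{ERC} for a version on
Banach spaces.

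\section{Preliminaries}

Throughout, $G$ is an abelian Polish group. We fix a compatible invariant
metric on it and write $|x|$ for the distance from $x$ to $0$. Thus
$|-x|=|x|$ and $|x+y|\le |x|+|y|$. Such a metric is automatically
complete. A {\em Brownian motion} on $G$ is a process $(X_t,t\ge0)$ with
$X_0=0$, continuous paths and stationary independent increments; no
symmetry is assumed. A {\em one-parameter subgroup} is a continuous
homomorphism from $\R$ into $G$.

We shall use the following consequence of Lusin's theorem several times.

\begin{lemma}
\label{lusin}
Let $f$ be a Borel map between two Polish metric spaces and let $P$ be a
probability on the first one, $S$. Let $Q_n$ be finite measures on
$S\times S$ whose marginals have uniformly integrable densities with
respect to $P$. If $Q_n\{d(x,y)>\delta\}\to0$ for every $\delta>0$, then
$Q_n\{d(f(x),f(y))>\eps\}\to0$ for every $\eps>0$.
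\end{lemma}
\proof
Given $\eta>0$, there is a compact set $L$ on which $f$ is continuous and
whose complement has mass at most $\eta$ for all the marginals. By
uniform continuity on $L$, there is $\delta>0$ such that
$$
Q_n\{d(f(x),f(y))>\eps\}\le 2\eta+Q_n\{d(x,y)>\delta\}
$$
for all $n$.
\qed

Let $(\Omega,\calF,P)$ be a probability space and let $H$ be a separable
closed subspace of $L^2(P)$ which consists of centered Gaussian variables
and generates $\calF$. All sigma algebras are taken modulo null sets.
Choose an orthonormal basis $(e_j,j\in J)$ of $H$, where $J$ is finite or
$J=\N$. The vector $w=(e_j)_{j\in J}$ has the standard Gaussian law
$\gamma$ on $\R^J$, and we identify $h\in H$ with its sequence of
coefficients in $\ell^2(J)$. Any random variable $Z$ with values in a
Polish space is of the form $F(w)$ with $F$ Borel. By the
Cameron--Martin theorem its shift
$$
\tau_hZ=F(w+h)
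$$
is well defined as an equivalence class. The operation $\tau_h$ commutes
with Borel functions of countably many variables, and
$\tau_hf=f+\langle f,h\rangle$ for $f\in H$. These two properties
determine it, so it does not depend on the basis. We recall three
standard facts, in which $K$ is a closed subspace of $H$ and $P_K$ is the
orthogonal projection onto it.
\begin{enumerate}
\item[(a)] $\tau_hZ\to Z$ in probability as $h\to0$ in $H$. This is a
case of Lemma \ref{lusin}.
\item[(b)] If $Z$ is $\sigma(K)$-measurable, then
$\tau_hZ=\tau_{P_Kh}Z$.
\item[(c)] If $\tau_hZ=Z$ for every $h\in K^\perp$, then $Z$ is
$\sigma(K)$-measurable. This follows from Fubini's theorem and the
zero-one law. In particular, a variable which is invariant under all the
shifts is constant.
\end{enumerate}
Recall also that for every centered Gaussian measure $\mu$ on a separable
Banach space $W$ there is a centered Gaussian Brownian motion $B$ on $W$
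such that $B_1$ has the law $\mu$ (cf.\ \cite{BOG}). We call it the
Brownian motion of $(W,\mu)$.

Finally we state the theorem of Hua, Song and Tudose \cite{HST}, with the
constants given by Mazhar \cite{MAZ}. Here $\gamma_n$ is the standard
Gaussian measure on $\R^n$.

\begin{thm}
\label{HST}
If $A\subset\R^n$ is compact and $\gamma_n(A)>2/3$, then $A+A+A$ contains
a compact convex set $C$ with $\gamma_n(C)\ge1/2$.
\end{thm}

\section{$H$-affine maps and their modifications}

We keep the Gaussian space $H$ of the preceding section.

\begin{defn}
A $G$-valued random variable $Z$ is called $H$-affine if, for every
$h\in H$, the variable $\tau_hZ-Z$ is almost surely constant. We denote
this constant by $D_hZ$.
\end{defn}
\remarks
\begin{itemize}
\item The exceptional set is allowed to vary with $h$.
\item The map $h\mapsto D_hZ$ is a homomorphism from $H$ into $G$, since
$\tau_{h+k}=\tau_h\tau_k$. It is continuous by (a).
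\item By (c), two $H$-affine variables with the same homomorphism differ
by a constant.
\end{itemize}

In infinite dimensions $\ell^2$ is a null set for $\gamma$, and we have
to extend this homomorphism to a Banach space of full measure. The
following lemma replaces the metric of $G$ by norms. What matters in it
is that the constants do not depend on the dimension.

\begin{lemma}
\label{norm}
There is a universal constant $c_0$ with the following property. Let
$p:\R^n\to\R_+$ be continuous, even and subadditive, and suppose that
$\gamma_n\{p\le r\}>2/3$. Then there is a norm $N$ on $\R^n$ such that
$$
p\le 6r\,(1+N)\qquad\mbox{and}\qquad \int N^2\,d\gamma_n\le c_0\,.
$$
\end{lemma}
\proof
Take a compact set $A\subset\{p\le r\}$ of measure greater than $2/3$ and
let $C\subset A+A+A$ be given by Theorem \ref{HST}. Then $D=C-C$ is a
symmetric convex body on which $p\le6r$. Let $N$ be its gauge. If
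$x\in\R^n$ and $m=\lfloor N(x)\rfloor+1$, then $x/m\in D$, hence
$$
p(x)\le m\,p(x/m)\le 6r\,(1+N(x))\,.
$$
The set $D$ contains $\frac12C+\frac12(-C)$, so the log-concavity of
$\gamma_n$ gives $\gamma_n(D)\ge1/2$. Thus the median of $N$ is at most
one. The $L^2$-norm of a norm under a centered Gaussian measure is at
most a universal multiple of its median (cf.\ \cite{L-T}, Section 3.1).
\qed

\begin{thm}
\label{version}
Let $Z$ be $H$-affine. Then there are a separable reflexive Banach space
$W$, continuously embedded in $\R^J$ with $\gamma(W)=1$, a continuous
homomorphism $\pi:W\to G$ and a point $a\in G$ such that
$$
Z=a+\pi(w)
$$
almost surely. Moreover $\pi$ maps closed balls onto compact sets, $W$
contains $H=\ell^2(J)$, and $\pi(h)=D_hZ$ for $h\in H$.
\end{thm}
\proof
Write $Z=F(w)$ and $\phi(h)=D_hZ$. If $J$ is finite, we take $W=\R^J$ and
$\pi=\phi$, and apply (c) to $Z-\phi(w)$. Assume then that $J=\N$.

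Let $p_n$ be the map of $\R^\N$ which keeps the first $n$ coordinates and
replaces the others by zero, and let $w'$ be an independent copy of $w$.
By Fubini's theorem, the relation $F(x+h)=F(x)+\phi(h)$ holds for
$dh\otimes\gamma$-almost all $(h,x)\in\R^n\times\R^\N$. The law of
$(p_n(w-w'),w')$ is absolutely continuous with respect to this measure.
Hence, with $z_n=w'+p_n(w-w')$,
$$
F(z_n)=F(w')+\phi\bigl(p_n(w-w')\bigr)
$$
almost surely. Each $z_n$ has the law $\gamma$, and $z_n\to w$ in
$\R^\N$. Lemma \ref{lusin} therefore gives
\begin{equation}
\label{series}
\phi\bigl(p_n(w-w')\bigr)\longrightarrow F(w)-F(w')
\qquad\mbox{in probability.}
\end{equation}

The sequence in (\ref{series}) is Cauchy in probability, and $w-w'$ has
the law of $\sqrt2\,w$. We can thus choose $n_1<n_2<\cdots$ such that the
blocks $x^0=p_{n_1}x$ and $x^k=p_{n_{k+1}}x-p_{n_k}x$ satisfy
$$
\gamma\left\{x:\ |\phi(\sqrt2\,x^k)|\le4^{-k}\right\}>2/3\,,
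\qquad k\ge1\,.
$$
On the $k$-th block, apply Lemma \ref{norm} to the function
$y\mapsto|\phi(\sqrt2\,y)|$, and evaluate the resulting inequality at
$x^k/\sqrt2$. We obtain a norm $N_k$ with
\begin{equation}
\label{block}
|\phi(x^k)|\le6\cdot4^{-k}\bigl(1+N_k(x^k)\bigr)\,,\qquad
\int N_k(x^k)^2\,d\gamma(x)\le c_0\,.
\end{equation}
Let $N_0$ be the Euclidean norm on the initial block, and let $W$ be the
space of all $x\in\R^\N$ for which
$$
\|x\|^2=\sum_{k\ge0}4^{-k}N_k(x^k)^2<\infty\,.
$$
As an $\ell^2$-sum of finite dimensional spaces, $W$ is a separable
reflexive Banach space. By (\ref{block}), $\int\|x\|^2d\gamma<\infty$, so
$\gamma(W)=1$. The coordinates span a dense subspace of $W^*$, hence
$\gamma$ is a centered Gaussian measure on $W$.

Since $N_k(x^k)\le2^k\|x\|$, we also get from (\ref{block})
$$
|\phi(x^k)|\le6\left(4^{-k}+2^{-k}\|x\|\right),\qquad k\ge1\,.
$$
The group $G$ is complete, so the series
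$$
\pi(x)=\sum_{k\ge0}\phi(x^k)
$$
converges uniformly on each ball of $W$. Its terms are homomorphisms,
each of which is a continuous function of finitely many coordinates.
Consequently $\pi$ is a homomorphism whose restrictions to balls are
weakly continuous. In particular $\pi$ is norm continuous, and it maps
closed balls, which are weakly compact, onto compact sets.

Along the subsequence $(n_k)$, the relation (\ref{series}) now reads
$\pi(w)-\pi(w')=F(w)-F(w')$. The independent variables $F(w)-\pi(w)$ and
$F(w')-\pi(w')$ are thus equal, hence constant. Finally, for $h\in H$,
the sets $W$ and $W-h$ both have full measure. So $h\in W$, and
$D_hZ=\pi(w+h)-\pi(w)=\pi(h)$.
\qed

\remark The relation (\ref{series}) is an expansion of It\^o--Nisio type
(cf.\ \cite{I-N}, and \cite{B-I} for metric linear spaces). It gives
convergence only in probability. The estimate (\ref{block}) makes the
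blocked series converge uniformly on convex sets of measure close to one.

\medskip
The theorem suggests the following terminology.

\begin{defn}
A Banach model over $G$ is a triple $(W,\mu,\pi)$, where $W$ is a
separable reflexive Banach space, $\mu$ is a centered Gaussian measure on
$W$, and $\pi:W\to G$ is a continuous homomorphism which maps closed
balls onto compact sets.
\end{defn}

\section{Brownian motions on abelian Polish groups}

Let $X$ be a Brownian motion on $G$. We restrict it to $[0,1]$ and
realize it on the Polish space $\Omega$ of continuous paths starting at
$0$, with the uniform metric $d$. We denote its law by $P$. In order to
apply Theorem \ref{version}, we need a Gaussian space in $L^2(P)$ for
which $X_1$ is $H$-affine.

Let $\calD_n$ be the set of dyadic subintervals of $[0,1]$ of length
$2^{-n}$. For an interval $I$, let $\calF_I$ be the sigma algebra
generated by the increments of $X$ within $I$, and put
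$f_I=E[f|\calF_I]$. Define
$$
H=\Bigl\{f\in L^2(P):\ f=\sum_{I\in\calD_n}f_I\ \mbox{ for every }n
\Bigr\}\,,\qquad H_I=H\cap L^2(\calF_I)\,.
$$
The elements of $H$ are centered, and $H$ is the orthogonal sum of the
spaces $H_I$, $I\in\calD_n$, the components of $f$ being the $f_I$.

Let $X'$ be an independent copy of $X$. If $A$ is a union of intervals of
some $\calD_n$, of total length $|A|$, we denote by $X^A$ the path which
has the increments of $X'$ on $A$ and those of $X$ elsewhere. Its law is
again $P$.

The next three lemmas amount to Tsirelson's linearization theorem
\cite{TS98}. We prove them in the form that we need, by his method of
noise stability (cf.\ also \cite{TS04}).

\begin{lemma}
\label{stable}
For $f\in L^2(P)$, we have $\|f(X^A)-f(X)\|_2\to0$ as $|A|\to0$. In
particular, $\max_{I\in\calD_n}\|f_I\|_2\to0$ for $f\in H$.
\end{lemma}
\proof
By commutativity and stationarity, $d(X^A,X)$ has the same law as
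$\sup_{t\le|A|}|X'_t-X_t|$, which tends to zero with $|A|$. By
Lemma \ref{lusin}, $f(X^A)-f(X)\to0$ in probability. The squares of these
variables are uniformly integrable, which gives the first claim. For
$f\in H$ we have $f(X^I)-f(X)=f_I(X')-f_I(X)$, whose norm is
$\sqrt2\,\|f_I\|_2$.
\qed

\begin{lemma}
\label{generate}
For every dyadic interval $I$, the space $H_I$ generates $\calF_I$.
\end{lemma}
\proof
Write $L^2_0$ for the centered part of $L^2$. By independence,
$$
L^2(P)=\bigoplus_{S\subset\calD_n}L_S\,,\qquad
L_S=\bigotimes_{I\in S}L_0^2(\calF_I)\,.
$$
Let $f_S$ be the component of $f$ in $L_S$. For $m>n$, the space $L_S$ is
the sum of those $L_{S'}$, $S'\subset\calD_m$, for which the set of
ancestors of $S'$ in $\calD_n$ is $S$. Hence the spaces
$$
V_{n,k}=\bigoplus_{S\subset\calD_n,\ \#S\le k}L_S
$$
decrease with $n$. Let $V_k$ be their intersection.

We first show that $\bigcup_kV_k$ is dense. Form a random set $A$ by
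selecting each interval of $\calD_n$ independently with probability
$\delta$. Averaging also over $A$, we have
$$
E\left[(f(X^A)-f(X))^2\right]
=2\sum_{S\subset\calD_n}\left(1-(1-\delta)^{\#S}\right)\|f_S\|_2^2\,.
$$
The probability that $|A|>\sqrt\delta$ is at most $\sqrt\delta$. By
Lemma \ref{stable}, the left side is therefore bounded by a quantity
$\eps(\delta)$ which is independent of $n$ and tends to zero with
$\delta$. For $k\ge1/\delta$ it follows that
${\rm dist}(f,V_{n,k})^2\le\eps(\delta)$ for all $n$, hence
${\rm dist}(f,V_k)^2\le\eps(\delta)$.

The space $V_0$ consists of the constants. Let $k\ge1$ and let
$f\in V_k$ be orthogonal to $V_{k-1}$. Its projection on $V_{n,k-1}$
tends to zero, so
$$
f=\lim_n\sum_{S\subset\calD_n,\ \#S=k}f_S\,.
$$
Fix one of these sets $S$ and let $m>n$. Since $f\in V_{m,k}$, a set
$S'\subset\calD_m$ which contributes to $f_S$ has exactly one element
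inside each $I\in S$. Thus
$$
f_S\in\bigotimes_{I\in S}\Bigl(\bigoplus_{I'\in\calD_m,\ I'\subset I}
L_0^2(\calF_{I'})\Bigr).
$$
As $m\to\infty$, the spaces in parentheses decrease to $H_I$. Hence
$f_S\in\bigotimes_{I\in S}H_I$, and $f$ is $\sigma(H)$-measurable. This
proves that $H$ generates $\calF_{[0,1]}$.

Finally, let $I\in\calD_n$ and $f\in L^2(\calF_I)$. The spaces $H_{I'}$,
for the other intervals $I'\in\calD_n$, are jointly independent of
$\calF_I$. Therefore $f=E[f|\sigma(H)]=E[f|\sigma(H_I)]$.
\qed

\begin{lemma}
\label{gauss}
Every $f\in H$ is a Gaussian random variable.
\end{lemma}
\proof
Fix $\eps>0$, let $M_n$ be the number of intervals $I\in\calD_n$ with
$|f_I|>\eps$, and put $\lambda_n=E[M_n]$. Then
$\lambda_n\le\|f\|_2^2/\eps^2$ and, by independence,
$E[M_n^2]\le\lambda_n+\lambda_n^2$. Consider the measure
$$
Q_n(\,\cdot\,)=\sum_{I\in\calD_n}
P\left\{(X,X^I)\in\cdot\,,\ |f_I(X)|>\eps\right\}
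$$
on $\Omega\times\Omega$. Its first marginal has the density $M_n$. Its
second marginal has the constant density $\lambda_n$, because $X^I$ is
independent of $f_I(X)$. These densities are bounded in $L^2(P)$.

Let $\omega_n(X)$ be the largest oscillation of $X$ on an interval of
$\calD_n$. The continuity of the paths and the Cauchy--Schwarz inequality
give
$$
Q_n\{d(x,y)>\delta\}\le
E\left[M_n\,1_{\{\omega_n(X)+\omega_n(X')>\delta\}}\right]
\longrightarrow0\,.
$$
By Lemma \ref{lusin}, $Q_n\{|f(x)-f(y)|>\eps/2\}\to0$. This last quantity
is at least
$$
\sum_{I\in\calD_n}P\{|f_I|>\eps\}\,P\{|f_I|\le\eps/2\}\,,
$$
which is at least $\lambda_n/2$ for large $n$ by Lemma \ref{stable}. Thus
$f$ is, for each $n$, the sum of the independent variables $f_I$, and
$\sum_IP\{|f_I|>\eps\}\to0$ for every $\eps>0$. By Khinchin's criterion
for normal convergence (cf.\ \cite{G-K}, Section 26), the law of $f$ is
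normal, possibly degenerate.
\qed

We are now in the setting of Section 2. The following lemma connects the
addition of $G$ with that of the Gaussian space.

\begin{lemma}
\label{affine}
The variable $X_1$ is $H$-affine.
\end{lemma}
\proof
Write $X_1=F(w)$ with $w=(e_j(X))_j$, and put $w'=(e_j(X'))_j$. Form
$A_n$ by selecting each interval of $\calD_n$ independently with
probability $1/2$. For $f,g\in H$, the sum
$$
c_n(f,g)=\sum_{I\in\calD_n,\ I\subset A_n}\langle f_I,g_I\rangle
$$
has mean $\frac12\langle f,g\rangle$ and variance at most
$\frac14\|g\|_2^2\max_I\|f_I\|_2^2$, which tends to zero. Passing to a
subsequence, we can fix deterministic sets $A_n$ such that
$c_n(e_i,e_j)\to\frac12\delta_{ij}$ for all $i,j$.

Let $u_n$ and $v_n$ be the coordinate vectors of the paths $X^{A_n}$ and
$X^{A_n^c}$, where $A_n^c$ is the union of the intervals not selected.
Together, these two paths have the same increments as $X$ and $X'$. Hence
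\begin{equation}
\label{swap}
u_n+v_n=w+w'\,,\qquad F(u_n)+F(v_n)=F(w)+F(w')\,.
\end{equation}
Put $s=(w+w')/2$, $y=(w-w')/2$ and $y_n=u_n-s$. The coordinates of these
three vectors are jointly Gaussian. The covariance of $u_n$ with $w'$ is
the matrix $(c_n(e_i,e_j))$, and its covariance with $w$ is the identity
minus this matrix. It follows that each of $s,y,y_n$ has covariance
$\frac12{\rm Id}$, that $s$ is independent of $(y,y_n)$, and that the
covariance of $y$ with $y_n$ tends to zero entrywise. So $(s,y,y_n)$
converges in law to a triple $(s,y,y')$ of independent vectors.

The second relation in (\ref{swap}) reads
$$
F(s+y_n)+F(s-y_n)=F(s+y)+F(s-y)\,.
$$
Each of the four arguments has the law $\gamma$. By Skorokhod's
representation theorem and Lemma \ref{lusin}, we may pass to the limit
and replace $y_n$ by $y'$. Fubini's theorem then shows that
$F(s+y)+F(s-y)$ is almost surely a function of $s$ alone. In other words,
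$$
F(w)+F(w')=\Phi(w+w')
$$
almost surely, for some Borel map $\Phi$. By the Cameron--Martin theorem
we may replace $(w,w')$ by $(w+h,w'-h)$, and this gives
$$
F(w+h)-F(w)=F(w')-F(w'-h)\,.
$$
The two sides are independent, hence they are constant.
\qed

We can now prove the main result.

\begin{thm}
\label{main}
Let $X$ be a Brownian motion on an abelian Polish group $G$. Then there
are a Banach model $(W,\mu,\pi)$ over $G$ and a one-parameter subgroup
$a$ such that $X$ has the same law as
$$
\bigl(a(t)+\pi(B_t),\ t\ge0\bigr)\,,
$$
where $B$ is the Brownian motion of $(W,\mu)$. Equivalently, $X$ is in
law the image of the Brownian motion with drift $(t,B_t)$ under a
continuous homomorphism from $\R\oplus W$ into $G$.
\end{thm}
\proof
Put $\psi(h)=D_hX_1$. A permutation $\sigma$ of $\calD_n$ defines a map
$T_\sigma$ of $\Omega$, which rearranges the corresponding pieces of the
path. This map preserves $P$ and, since $G$ is abelian, it leaves $X_1$
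unchanged. The operator $U_\sigma f=f\circ T_\sigma$ permutes the spaces
$L_0^2(\calF_I)$, $I\in\calD_m$, for each $m\ge n$. It therefore
restricts to a unitary operator on $H$. Computing the shift in the basis
$(U_\sigma e_j)$, we find
$\tau_{U_\sigma h}X_1=(\tau_hX_1)\circ T_\sigma$, that is,
$$
\psi(U_\sigma h)=\psi(h)\,.
$$
Let $K\subset H$ be the space of vectors fixed by all the $U_\sigma$, for
all $n$. The kernel of $\psi$ is a closed subgroup which contains the
linear spaces $(U_\sigma-{\rm Id})H$. So it contains the closure of their
sum, which is $K^\perp$. Hence $\psi=\psi\circ P_K$, and $X_1$ is
$\sigma(K)$-measurable by (c).

Choose an orthonormal basis $(k^j)$ of $K$ and apply
Theorem \ref{version} to $X_1$ and the Gaussian space $K$. We obtain a
Banach model $(W,\mu,\pi)$, where $W$ is a sequence space containing $K$,
$\mu$ is the standard Gaussian product measure, and $\pi=\psi$ on $K$.

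For $h\in H$ and dyadic $t\in[0,1]$, write $h_t=E[h|\calF_{[0,t]}]$. If
$k,k'\in K$, then $\langle k_I,k'_I\rangle$ is the same for all
$I\in\calD_n$, so it equals $2^{-n}\langle k,k'\rangle$. The coordinates
of
$$
B_t=(k^j_t)_j
$$
are therefore independent standard Brownian motions, observed at dyadic
times. Thus $B$ has the law of the Brownian motion of $(W,\mu)$ at these
times, and it extends almost surely to a continuous $W$-valued path on
$[0,1]$.

Let us compare the shifts of $\pi(B_t)$ and of $X_t$, for dyadic $t$.
Since $\langle k^j_t,h\rangle=\langle k^j,h_t\rangle$, we have
$\tau_hB_t=B_t+P_Kh_t$, hence
$$
\tau_h\pi(B_t)-\pi(B_t)=\psi(P_Kh_t)=\psi(h_t)\,.
$$
By Lemma \ref{generate}, $X_t$ is measurable with respect to the subspace
$\{f_t:f\in H\}$, and $X_1-X_t$ is measurable with respect to its
orthogonal complement. So (b) gives
$$
\tau_hX_t-X_t=\tau_{h_t}X_t-X_t=\tau_{h_t}X_1-X_1=\psi(h_t)\,.
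$$
By (c), $X_t-\pi(B_t)$ is a constant $a(t)$. Both processes are
continuous, so $a$ extends continuously to $[0,1]$ and, almost surely,
$$
X_t=a(t)+\pi(B_t)\qquad\mbox{for all }t\in[0,1]\,.
$$

The maps $T_\sigma$ permute the increments of $X$ and of $B$ over the
intervals of $\calD_n$ in the same way. Hence $a$ has the same increment
over all these intervals. By continuity, $a(s+t)=a(s)+a(t)$ whenever
$s,t\ge0$ and $s+t\le1$, and $a$ extends to a one-parameter subgroup.
Finally, $X$ and $a+\pi(B)$ have stationary independent increments, so
the equality of their laws on $[0,1]$ implies their equality on $\R_+$.
\qed

\section{Gaussian measures and the Kac--Bernstein theorem}

In this section we assume that the map $\Delta x=2x$ is a bijection of
$G$. Its inverse is then continuous, by the open mapping theorem for
Polish groups. For a measure $\lambda$ we denote by $\Delta\lambda$ its
image under $\Delta$, and by $\check\lambda$ its image under
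$x\mapsto-x$.

\begin{defn}
Two probability measures $\alpha,\beta$ on $G$ form a Bernstein pair if,
for independent variables $\xi,\eta$ with these laws, $\xi+\eta$ and
$\xi-\eta$ are independent. A measure $\nu$ is called Gaussian if
$(\nu,\nu)$ is a Bernstein pair.
\end{defn}

On locally compact groups such pairs are studied through a functional
equation for their Fourier transforms (cf.\ \cite{FEL}). Here we work
with the measures themselves. Fix a Bernstein pair $(\alpha,\beta)$.
Writing $2\xi$ and $2\eta$ as the sum and the difference of $\xi+\eta$
and $\xi-\eta$, we get
$$
\Delta\alpha=\alpha*\alpha*\beta*\check\beta\,,\qquad
\Delta\beta=\beta*\beta*\alpha*\check\alpha\,.
$$
Hence $\Delta(\alpha*\check\alpha)=\Delta(\beta*\check\beta)$. So
$\alpha$ and $\beta$ have the same symmetrization $\rho$, and
\begin{equation}
\label{scaling}
\Delta\rho=\rho^{*4}\,,\qquad
\Delta\alpha=\alpha*\alpha*\rho\,,\qquad
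\Delta\beta=\beta*\beta*\rho\,.
\end{equation}
Subtracting an independent copy of $(\xi,\eta)$, we see that $\rho$ is
Gaussian. For a positive dyadic number $t=m4^{-k}$, put
$$
\rho_t=(\Delta^{-k}\rho)^{*m}\,.
$$
By (\ref{scaling}) this does not depend on the representation of $t$. The
measures $\rho_t$ are symmetric and satisfy $\rho_s*\rho_t=\rho_{s+t}$
and $\Delta\rho_t=\rho_{4t}$. The next two lemmas turn this semigroup
into a Brownian motion. The first uses a standard compactness argument
for convolution semigroups, and the second uses Fernique's squaring of
tail probabilities.

\begin{lemma}
\label{haar}
There is a compact subgroup $C$ with $2C=C$ such that $\rho_t$ converges
weakly to the Haar probability $m_C$ of $C$ as $t\to0$. All the measures
$\rho_t$ are $C$-invariant.
\end{lemma}
\proof
Let $U$ and $V$ be independent with the laws $\rho_t$ and $\rho_{1-t}$,
where $t<1$. Then $2U=(U+V)+(U-V)$ is a sum of two variables of law
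$\rho$. As $\Delta^{-1}$ is continuous, the family $(\rho_t,t\le1)$ is
tight.

Let $M$ be the set of its limit points as $t\to0$. It is a non-empty
commutative semigroup under convolution. Let $\lambda=\lim\rho_{t_n}$ and
$\lambda'=\lim\rho_{s_n}$ be in $M$. Passing to a subsequence of $(s_n)$,
we may assume that $s_n<t_n$. Any limit point $\kappa$ of
$(\rho_{t_n-s_n})$ then belongs to $M$ and satisfies
$\lambda=\lambda'*\kappa$. So $M$ is a group.

The unit of $M$ is an idempotent probability measure on a Polish group,
hence it is the Haar measure $m_C$ of a compact subgroup $C$
(cf.\ \cite{PAR}, Chapter III, Theorem 3.1). Every element of $M$ is
$C$-invariant and is a convolution factor of $m_C$, so it is a translate
of $m_C$. If $\lambda=\lim\rho_{t_n}$ and $\kappa$ is a limit point of
$(\rho_{t_n/2})$, then $\kappa$ is a symmetric element of $M$ and
$\lambda=\kappa*\check\kappa=m_C$. Thus $M=\{m_C\}$.

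The relation $\Delta\rho_t=\rho_{4t}$ now gives $2C=C$. Letting $s\to0$
along a subsequence in $\rho_t=\rho_{t-s}*\rho_s$ gives the invariance
for $t\le1$, hence for all $t$.
\qed

\begin{lemma}
\label{embed}
If $C=\{0\}$, there is a Brownian motion $Y$ on $G$ such that $Y_t$ has
the law $\rho_t$ for all dyadic $t>0$.
\end{lemma}
\proof
Let $Y$ be the process with stationary independent increments, indexed by
the dyadic numbers, which is defined by $(\rho_t)$. Reflection at a first
passage time, on finite sets of times, gives L\'evy's inequality in the
form
$$
P\Bigl\{\sup_{s\le t}|2Y_s|>2r\Bigr\}\le2\,\rho_t\{|x|>r\}\,.
$$
Since $\Delta^{-1}$ is continuous, for each $\eps>0$ there is $r>0$ such
that
\begin{equation}
\label{levy}
q(t,\eps):=P\Bigl\{\sup_{s\le t}|Y_s|>\eps\Bigr\}
\le2\,\rho_t\{|x|>r\}
\end{equation}
for all $t$. In particular $q(t,\eps)\to0$ as $t\to0$.

Choose $t_0=2^{-n_0}$ with $q(t_0,\eps/2)\le1/2$. For $t=2^{-n}\le t_0$,
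the first $t_0/t$ increments of $Y$ over steps of length $t$ are then all
of size at most $\eps$ with probability at least $1/2$. By independence,
$$
\rho_t\{|x|>\eps\}\le(t/t_0)\log2\,.
$$
Now let $t=4^{-k}$, so that $\rho_t=\Delta^{-k}\rho$ is Gaussian. If
$U,V$ are independent with the law $\rho_t$, then $U+V$ and $U-V$ are
independent with the law $\rho_{2t}$. Both have size greater than $\eps$
when $|U|>2\eps$ and $|V|\le\eps$. Hence
$$
\rho_t\{|x|>2\eps\}\;\rho_t\{|x|\le\eps\}
\le\bigl(\rho_{2t}\{|x|>\eps\}\bigr)^2=O(t^2)\,.
$$
Together with (\ref{levy}), this gives $q(4^{-k},\eps)=O(16^{-k})$ for
every $\eps>0$. Thus $\sum_k4^kq(4^{-k},\eps)<\infty$. By the
Borel--Cantelli lemma, $Y$ is almost surely uniformly continuous on
bounded sets of dyadic times. Its continuous extension is the required
Brownian motion.
\qed

\begin{thm}
\label{KB}
Let $G$ be an abelian Polish group on which $x\mapsto2x$ is bijective.
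Two probability measures $\alpha,\beta$ on $G$ form a Bernstein pair if
and only if there are a compact subgroup $C$ with $2C=C$ and a Banach
model $(W,\mu,\pi)$ over $G/C$ such that
\begin{enumerate}
\item $\alpha$ and $\beta$ are $C$-invariant,
\item their images in $G/C$ are translates of the image measure
$\pi(\mu)$.
\end{enumerate}
\end{thm}
\proof
Assume that $(\alpha,\beta)$ is a Bernstein pair and let $C$ be given by
Lemma \ref{haar}. By (\ref{scaling}),
\begin{equation}
\label{factor}
\alpha=(\Delta^{-1}\alpha)^{*2}*\rho_{1/4}\,,
\end{equation}
so $\alpha$ is $C$-invariant, and the same holds for $\beta$. The group
$G/C$ is Polish, doubling is bijective on it because $2C=C$, and the
images of $\alpha$ and $\beta$ form a Bernstein pair. We may therefore
pass to the quotient and assume that $C=\{0\}$.

By Lemma \ref{embed} and Theorem \ref{main}, $\rho_t$ is the law of
$a(t)+\pi(B_t)$ for some Banach model. Since
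$\rho_{1/2}=\rho_{1/4}*\check\rho_{1/4}$, the drift cancels, and
$\rho_{1/2}=\pi(\mu)$ if we take for $\mu$ the law of $B_{1/2}$.
Iterating (\ref{factor}), we get
$$
\alpha=\kappa_k*\rho_{(1-2^{-k})/2}\,,\qquad
\kappa_k=(\Delta^{-k}\alpha)^{*2^k}\,.
$$
Here $\kappa_k*\check\kappa_k=\rho_{2^{-k}}\to\delta_0$. By Fubini's
theorem there are points $b_k$ such that
$\kappa_k*\delta_{-b_k}\to\delta_0$, hence
$\alpha*\delta_{-b_k}\to\rho_{1/2}$. By tightness, $(b_k)$ has a limit
point $b$, and $\alpha=\delta_b*\pi(\mu)$. The argument for $\beta$ is
the same.

Conversely, assume the two conditions. The images of $\xi+\eta$ and
$\xi-\eta$ in $G/C$ are independent, because $\mu$ is Gaussian and $\pi$
is a homomorphism. Since $2C=C$, the joint law of $\xi+\eta$ and
$\xi-\eta$ is invariant under $C\times C$. Such a law is determined by
its image in $(G/C)^2$, so it is a product measure.
\qed

\section{Some applications}

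We begin with the linear case, where no compact subgroup can occur.

\begin{cor}
\label{F-cor}
Let $\nu$ be a probability measure on a separable real $F$-space $E$.
The following are equivalent:
\begin{enumerate}
\item $\nu$ is Gaussian,
\item $\nu$ is the law at time one of a Brownian motion on $E$,
\item $\nu$ is a translate of the image of a centered Gaussian measure on
a separable reflexive Banach space under an injective compact linear
operator.
\end{enumerate}
In this case, for every $\eps>0$, there is a convex compact set
$L\subset E$ with $\nu(L)>1-\eps$.
\end{cor}
\proof
A compact subgroup of $E$ is bounded, so each of its elements satisfies
$x=n^{-1}(nx)\to0$. It is therefore trivial. A continuous homomorphism
between real topological vector spaces is linear over the rationals,
hence linear. By Theorems \ref{KB} and \ref{main} respectively, each of
the first two conditions thus implies that $\nu=\delta_b*\pi(\mu)$ for a
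Banach model in which $\pi$ is a compact linear operator. Replacing $W$
by $W/\ker\pi$ gives the third condition. The third condition clearly
implies the first, and it implies the second by means of the process
$tb+\pi(B_t)$. For $L$ we take the image of a large closed ball of $W$,
translated by $b$.
\qed

\paragraph{Example:}
The corollary applies to every separable quasi-Banach space, even to one
with no nonzero continuous linear functional. Moreover, if $X$ is a
Brownian motion on a separable $F$-space, then its path on $[0,1]$ is
almost surely Riemann integrable and has a compact closed convex hull.
Indeed, both properties hold for continuous paths in $\R\oplus W$ and are
preserved by continuous linear maps. In contrast, by a theorem of Mazur
and Orlicz, every $F$-space which is not locally convex contains a
continuous path which is not Riemann integrable (cf.\ \cite{ROL}).

\medskip
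Since $\pi$ is continuous, the classical theorems on Wiener space carry
over to arbitrary abelian Polish groups.

\begin{cor}
Let $X$, $a$ and $(W,\mu,\pi)$ be as in Theorem \ref{main}. Let
$\mathcal{H}$ be the Cameron--Martin space of $(B_t,t\in[0,1])$. Then:
\begin{enumerate}
\item Almost surely, every point of the path of $X$ lies on a
one-parameter subgroup of $G$.
\item $E[\exp(c\sup_{t\le1}|X_t|^2)]<\infty$ for some $c>0$.
\item The support of the law of $X$ in $C([0,1],G)$ is the closure of the
set $\{a+\pi\circ h:\ h\in\mathcal{H}\}$.
\item As $\eps\to0$, the processes $(X_{\eps t},t\in[0,1])$ satisfy the
large deviation principle with speed $1/\eps$ and the good rate function
$$
x\longmapsto\inf\left\{\tfrac12|h|_{\mathcal{H}}^2:\
h\in\mathcal{H},\ \pi\circ h=x\right\}.
$$
\end{enumerate}
\end{cor}
\proof
For the first claim use the subgroup $r\mapsto a(rt)+\pi(rB_t)$. For the
second, $\pi$ is bounded on the unit ball, so additivity gives
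$|\pi(x)|\le c'(1+\|x\|)$, and we apply Fernique's theorem to $B$. The
map $x\mapsto\pi\circ x$ is continuous from $C([0,1],W)$ into
$C([0,1],G)$. The third claim follows, because the support of the law of
$B$ is the closure of $\mathcal{H}$. For the last one,
$(X_{\eps t})$ has the law of $(a(\eps t)+\pi(\sqrt\eps\,B_t))$, and
$a(\eps t)\to0$ uniformly on $[0,1]$. We conclude by the Gaussian large
deviation principle (cf.\ \cite{BOG}) and the contraction principle.
\qed

\paragraph{Example:}
An abelian Polish group carries a nonzero Brownian motion if and only if
it has a nonzero one-parameter subgroup. Arcwise connectedness is not
enough. The measurable subsets of $[0,1]$ modulo null sets form an
arcwise connected Polish group under symmetric difference. All its
elements satisfy $2x=0$, so its only Brownian motion is the constant one.

\end{document}
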